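\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Quasi-periodic strips and waveguides]{Quasi-periodic strips and waveguides: generic gap opening and its topological obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on a strip of width $W$ whose potential is a continuous quasi-periodic function with $d$ frequencies. For $W=1$ a generic potential is known to give a Cantor spectrum. We show that this holds on the strip if and only if $d\le3$ or $W\le2$. In all other cases there are arbitrarily weak potentials whose spectrum contains an interval that survives every small perturbation. Both statements follow from one criterion, which asks whether the waves travelling in opposite directions admit a nowhere degenerate coupling. The obstruction also occurs in a planar Dirichlet waveguide.
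\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the opening of spectral gaps in waveguides that are modulated quasi-periodically along their axis. On the line, an almost periodic potential has a dense set of Bragg resonances, and one expects its spectrum to be a Cantor set. For limit-periodic potentials this goes back to \cite{AS,Mo}. For quasi-periodic ones it was proved by Avila, Bochi and Damanik \cite{ABD1}: for any number of rationally independent frequencies, a generic continuous potential gives a Cantor spectrum. Generically, all gaps allowed by the gap labelling theorem are even open \cite{ABD2}. Interval spectrum does occur for analytic potentials with several frequencies \cite{GSV}, but by \cite{ABD1} it is destroyed by uniformly small perturbations.

Much less is known when waves can propagate in several channels. Cantor spectra have been obtained for separable potentials in $\RR^d$ \cite{DFG} and, recently, for generic monotone potentials on multidimensional lattices \cite{KPS}. The basic model with finitely many channels is the strip $\ZZ\times\{1,\dots,W\}$, see \cite{KS}. It is natural to ask whether the theorem of \cite{ABD1} holds there. The proof in \cite{ABD1} is specific to $2\times2$ transfer matrices, and we know of no answer for $W\ge2$. Topological obstructions to hyperbolicity are known for cocycles that are not homotopic to a constant \cite{He,DK}. They do not apply here, because the transfer matrix of a Schr\"odinger operator is always homotopic to a constant.

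Our starting point is the analysis of periodic waveguides by Borisov and Pankrashkin \cite{BP}. They consider an energy at which exactly two band functions meet, with slopes of opposite signs. First-order perturbation theory reduces the problem to a $2\times2$ matrix, and the bands split when the matrix element coupling the two waves is non-zero. For several open channels this number must be replaced by an invertible matrix. For a quasi-periodic perturbation the matrix depends on a point of a torus, and it must be invertible at every point.

In the present paper we turn this condition into a criterion and use it to answer the question for every width and every frequency vector. The theorem of \cite{ABD1} extends to the strip exactly when there are at most three frequencies or at most two channels. Otherwise it fails, already for arbitrarily weak trigonometric polynomials. The general plan of the positive part follows \cite{ABD1} and uses a theorem of Bochi and Viana \cite{BV}, as well as ideas of Bochi and Navas \cite{BN} and of Bochi \cite{Bo}, which are indicated where they occur. To the best of our knowledge, the criterion, the threshold and the stable intervals are new.

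\section{Formulation of the problem and the main result}

Let $\TT^d=\RR^d/\ZZ^d$, $d\ge1$. Fix $\alpha\in\RR^d$ such that the components of $\beta:=(\alpha,1)$ are rationally independent. Let $\Delta$ be the $W\times W$ matrix with $\Delta_{jl}=1$ for $|j-l|=1$ and $\Delta_{jl}=0$ otherwise. For $v\in C(\TT^d,\RR^W)$ and $\theta\in\TT^d$ we consider in $\ell^2(\ZZ,\CC^W)$ the operator
\begin{equation}\label{H}
(H_{v,\theta}u)(n)=u(n+1)+u(n-1)+\big(\Delta+\diag v(\theta+n\alpha)\big)u(n).
\end{equation}
Its spectrum $\Sigma_v$ does not depend on $\theta$. Potentials and matrix functions carry the supremum norm.

A \emph{cocycle} is a continuous map $B:\TT^d\to\Sp(2W,\RR)$. We regard it as an automorphism of the bundle $\TT^d\times\RR^{2W}$ covering the shift $\theta\mapsto\theta+\alpha$, and we write $B^n$ for its iterates. The cocycles $B(\theta)$ and $Z(\theta+\alpha)^{-1}B(\theta)Z(\theta)$, with $Z$ continuous and symplectic, are called \emph{conjugate}. The transfer matrices of \eqref{H} at energy $E$ form the cocycle $S_{v-E}$, where $E$ is subtracted from each component of $v$ and
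\[
S_v(\theta):=S(v(\theta)),\qquad S(a):=\begin{pmatrix}-\Delta-\diag a&-I\\ I&0\end{pmatrix}.
\]

A \emph{trichotomy} for $B$ is a continuous invariant splitting $F^u\oplus F^c\oplus F^s$ such that, for some $C>0$, $\lambda>\mu\ge0$ and all $n\ge0$,
\[
\|B^{-n}|_{F^u}\|\le Ce^{-\lambda n},\qquad \|B^{\pm n}|_{F^c}\|\le Ce^{\mu n},\qquad \|B^{n}|_{F^s}\|\le Ce^{-\lambda n}.
\]
The centre $F^c$ is \emph{neutral} if $\mu>0$ can be taken arbitrarily small, with $C$ depending on $\mu$. The cocycle is \emph{hyperbolic} if it has a trichotomy with $F^c=0$. Since the symplectic form is invariant, $F^u$ and $F^s$ are isotropic and symplectically orthogonal to $F^c$. Hence $F^c$ is a symplectic bundle, and we denote its rank by $2m$. We use two standard facts.
\begin{itemize}
\item[(F1)] $E\notin\Sigma_v$ if and only if $S_{v-E}$ is hyperbolic. See \cite{Jo} for $W=1$, \cite{HP} for strips, and \cite{JO} for differential systems.
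\item[(F2)] A trichotomy persists under small perturbations, and its three bundles vary continuously. The same holds for linear differential systems, with bounds depending only on $C,\lambda,\mu$ and the norms of the three projections \cite{Co,SS2}.
\end{itemize}

If $F$ is an invariant subbundle, its \emph{suspension} is
\[
\widetilde F:=(F\times\RR)\big/\big((\xi,t+1)\sim(B\xi,t)\big).
\]
The map $(\theta,t)\mapsto(\theta+t\alpha,t)$ makes $\widetilde F$ a vector bundle over $\TT^{d+1}$. Translation in $t$ defines a linear flow $\Phi^t$ on $\widetilde F$, which covers $y\mapsto y+t\beta$.

A symplectic bundle has a compatible Hermitian structure, unique up to homotopy. We call the bundle \emph{real} if it has a Lagrangian subbundle. Equivalently, it is the complexification of a real bundle. Equivalently again, it carries a continuous field of \emph{conjugations}, that is, of antiunitary involutions $\kappa$. In a unitary frame $\kappa w=b\bar w$ with a symmetric unitary matrix $b$.

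\begin{theorem}\label{main}
The following assertions hold.
\begin{enumerate}\def\theenumi{A\arabic{enumi}}
\item\label{A1} Let $B$ be a cocycle with a trichotomy. If $\widetilde F^c$ is not real, then no cocycle in some neighbourhood of $B$ is hyperbolic. If $\widetilde F^c$ is real and $F^c$ is neutral, then $B$ is a limit of hyperbolic cocycles.
\item\label{A2} Let $d\le3$ or $W\le2$. For every $E\in\RR$ the set $\{v:E\notin\Sigma_v\}$ is open and dense in $C(\TT^d,\RR^W)$. For all $v$ in a dense $G_\delta$ set, $\Sigma_v$ is a Cantor set.
\item\label{A3} Let $d\ge4$ and $W\ge3$. There are trigonometric polynomials $v_*$ of arbitrarily small norm such that, for some $r=r(v_*)>0$,
\[
[-r,r]\subset\Sigma_v\quad\text{for all }v\in C(\TT^d,\RR^W)\text{ with }\|v-v_*\|<r.
\]
\end{enumerate}
\end{theorem}

Some comments may help to read the proof.

\begin{remark}
Assertion (\ref{A1}) is a global form of the non-degeneracy condition of \cite{BP}. Let $w\in\CC^m$ be the amplitudes of the right-moving waves in a real solution, so that $\bar w$ describes the left-moving ones. A weak resonant perturbation gives at first order the equation $\dot w=\e b\bar w$ with a symmetric matrix $b$. For constant $b$ this equation is hyperbolic exactly when $b$ is invertible. For $m=1$, $b$ plays the role of the matrix element of \cite{BP}. A bundle is real exactly when it carries a continuous, everywhere invertible coupling $b$.
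\end{remark}

\begin{remark}
For (\ref{A3}) we use three channels and the rank one coupling $b=zz^{T}$, where the unit vector $z\in\CC^3$ covers the sphere $S^5$. This blocks one channel and leaves open the plane $z^\perp$, which turns out to admit no invertible coupling. The bundle $z^\perp$ is stably trivial, so neither Chern classes nor $K$-theory detect the obstruction.
\end{remark}

\section{Proof of the main result}

We shall use the following observation twice. If $\beta\in\RR^D$, $D\ge2$, has rationally independent components, then
\begin{equation}\label{small}
\inf\big\{|M\beta|:M\in GL(D,\ZZ)\big\}=0.
\end{equation}
Indeed, the Euclidean algorithm applied to two components produces an arbitrarily small non-zero component, and the others can be reduced modulo it. In particular, the numbers $\la n,\beta\ra$, $n\in\ZZ^D$, are dense in $\RR$.

\subsection*{Step 1: Realization of perturbations by potentials}
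Put $K=2W^2+1$ and $\Pi(a_0,\dots,a_{K-1}):=S(a_{K-1})\cdots S(a_0)$. The first lemma is an infinitesimal version of the Zariski density established in \cite{GM}.

\begin{lemma}\label{control}
There are arbitrarily small $a\in\RR^W$ such that $S(a)$ is symplectically conjugate to a diagonal unitary matrix, and $\Pi:(\RR^W)^K\to\Sp(2W,\RR)$ is a submersion at $(a,\dots,a)$. Consequently, $\Pi$ is a submersion on an open dense set.
\end{lemma}

\begin{proof}
The Jacobi matrix $\Delta+\diag a$ has simple eigenvalues $\nu_j$, and its normalized real eigenvectors satisfy $\phi_j(1)\ne0$. We have $\partial\nu_j/\partial a(p)=\phi_j(p)^2$. The determinant of this matrix is real analytic in $a\in\RR^W$. It is non-zero for $a=t(1,\dots,W)$ with large $t$, hence on an open dense set, and there $a\mapsto\nu$ is a local diffeomorphism. The spectrum of $\Delta$ lies in $(-2,2)$. So we can choose an arbitrarily small $a$ in that set with $\nu_j=-2\cos k_j$, where $k_1,\dots,k_W,\pi$ are real and rationally independent. Then $S(a)$ splits into $W$ elliptic $2\times2$ blocks, which gives the first claim.

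Identify the Lie algebra of $\Sp(2W,\RR)$ with the quadratic forms on the space of solutions of the difference equation. We have
\[
S(a)^{-1}\frac{\partial S(a)}{\partial a(p)}=\begin{pmatrix}0&0\\ e_pe_p^T&0\end{pmatrix},
\]
so $\Pi^{-1}\partial\Pi/\partial a_n(p)$ corresponds, up to a sign, to the form $u\mapsto u(n,p)^2$. We must show that these forms span all quadratic forms, and we may do so over $\CC$. Write
\[
u(n)=\sum_j\big(c_je^{\iu k_jn}+c_j'e^{-\iu k_jn}\big)\phi_j .
\]
Then $u(n,p)^2$ is a combination of exponentials in $n$ with the frequencies $0$, $\pm(k_j+k_l)$ for $j\le l$, and $k_j-k_l$ for $j\ne l$. These $K$ frequencies are distinct modulo $2\pi$. By the Vandermonde determinant, each coefficient belongs to the span. Taking $p=1$ we obtain $c_jc_l$, $c_j'c_l'$ and, for $j\ne l$, $c_jc_l'$. The zero frequency gives $\sum_j\phi_j(p)^2c_jc_j'$ for every $p$, and hence every $c_jc_j'$. The last claim holds because $\Pi$ is polynomial.
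\end{proof}

The second lemma adapts the projection argument of \cite{ABD1}.

\begin{lemma}\label{project}
Suppose that $\Pi$ is a submersion at $\mathbf a(\theta_0)$ for some $\theta_0$, where $\mathbf a(\theta):=(v(\theta+j\alpha))_{0\le j<K}$. Then every cocycle $B$ sufficiently close to $S_v$ is conjugate to some $S_{v'}$, and $\|v'-v\|\to0$ as $\|B-S_v\|\to0$.
\end{lemma}

\begin{proof}
Near $(\mathbf a(\theta_0),\Pi(\mathbf a(\theta_0)))$ there is a smooth map $\Psi$ with
\[
\Pi(\Psi(\mathbf a,G))=G,\qquad \Psi(\mathbf a,\Pi(\mathbf a))=\mathbf a .
\]
Fix an open ball $O\ni\theta_0$ so small that the sets $\overline O+j\alpha$, $0\le j<K$, are disjoint, and that $(\mathbf a(\theta),S_v^K(\theta))$ lies in the domain of $\Psi$ for $\theta\in\overline O$.

We first move the perturbation into $O$. Let $\chi:\TT^d\to[0,1]$ be continuous, equal to $1$ outside $O$ and to $0$ on a smaller ball $O'$. Choose $N$ such that every orbit segment of length $N$ meets $O'$. Put $Z_0=I$ and
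\[
Z_{n+1}(\theta+\alpha):=\exp\Big(\chi(\theta)\log\big(B(\theta)Z_n(\theta)S_v(\theta)^{-1}\big)\Big),\qquad 0\le n\le N .
\]
For $B$ close to $S_v$ these maps are well defined, symplectic and close to $I$. Each visit to $O'$ resets the recursion to $I$, so $Z_{N+1}=Z_N$. Therefore $B_1(\theta):=Z_N(\theta+\alpha)^{-1}B(\theta)Z_N(\theta)$ is close to $S_v$ and equals $S_v$ outside $O$.

For $\theta\in\overline O$ put $(v'(\theta+j\alpha))_{0\le j<K}:=\Psi(\mathbf a(\theta),B_1^K(\theta))$, and put $v'=v$ elsewhere. This function is continuous, since $B_1^K=S_v^K$ on $\partial O$, and it is close to $v$. Define $Y(\theta+j\alpha):=S_{v'}^j(\theta)B_1^j(\theta)^{-1}$ for $\theta\in\overline O$, $0\le j<K$, and $Y=I$ elsewhere. Then $Y$ is continuous. Since $S_{v'}^K=B_1^K$ on $\overline O$, we have $Y(\theta+\alpha)B_1(\theta)=S_{v'}(\theta)Y(\theta)$ everywhere.
\end{proof}

\subsection*{Step 2: Necessity of the coupling}
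Let $B$ have a trichotomy, and let $B'$ be close to $B$. Join the two cocycles by a short path. By (F2), the suspended centres along this path form a symplectic bundle over $\TT^{d+1}\times[0,1]$. Hence the suspended centres of $B$ and $B'$ are isomorphic.

Suppose that $B'$ is hyperbolic, and let $F^u,F^c,F^s$ now denote its perturbed trichotomy. The vectors whose backward orbits tend to zero form an invariant Lagrangian subbundle $L$, which contains $F^u$. Taking symplectic complements, we get $L\subset F^u\oplus F^c$. Thus $L\cap F^c$ is an invariant Lagrangian subbundle of $F^c$, and its suspension shows that $\widetilde F^c$ is real. This proves the first half of (\ref{A1}).

\subsection*{Step 3: Reduction to a unitary centre}
Let $F^c$ be neutral. We show that a small perturbation of $B|_{F^c}$ preserves a compatible metric. For trivial bundles this is a result of \cite{BN}, and we give a direct argument.

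For $\eta>0$ define quadratic forms on $F^c_\theta$ by
\[
g_\theta(\xi):=\sum_{n\in\ZZ}e^{-\eta|n|}|B^n(\theta)\xi|^2,\qquad h_\theta(\xi):=g_{\theta+\alpha}(B(\theta)\xi).
\]
The series converges uniformly, and $e^{-\eta}g\le h\le e^{\eta}g$. Fix a compatible metric on $F^c$, independent of $\eta$, and use its unitary frames. Then $g,h$ are positive matrices and the symplectic form is the standard matrix $J$. Put $g^\star:=J^Tg^{-1}J$. A positive matrix is symplectic exactly when $g^\star=g$.

The geometric mean $p\#q$ of two positive matrices is the unique positive solution $X$ of $Xp^{-1}X=q$. It is symmetric, monotone, and homogeneous of degree $1/2$ in each argument, and it commutes with inversion and with congruences \cite[Ch.~4]{Bh}. Hence $\hat g:=g\#g^\star$ and $\hat h:=h\#h^\star$ are compatible metrics. Moreover, $\hat h$ is the pull-back of $\hat g$ by $B$, and $e^{-\eta}\hat g\le\hat h\le e^\eta\hat g$.

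Put $Z:=\hat h^{-1}\#\hat g$. This is a continuous field of positive matrices with $Z^\star=Z$ and $Z\hat hZ=\hat g$. If $Z\xi=\zeta\xi$, then $\zeta^2\hat h(\xi)=\hat g(\xi)$, so $|\log\zeta|\le\eta/2$. Extend $Z$ by the identity on $F^u\oplus F^s$. Then $BZ$ is a cocycle $O(\eta)$-close to $B$, with the same invariant bundles, and it is unitary on $(F^c,\hat g)$. Its suspended centre is isomorphic to that of $B$, through the path $BZ^s$, $0\le s\le1$.

\subsection*{Step 4: A slowly varying coupling and the splitting}
Note first that if two conjugations $\kappa,\kappa'$ are close, then
\begin{equation}\label{root}
R:=(\kappa'\kappa)^{1/2}\ \text{ is unitary, close to $I$, and }\ R\kappa R^{-1}=\kappa' .
\end{equation}
This follows from $\kappa R\kappa=R^{-1}$. The idea of the next lemma, to shorten a homotopy and spread it over long orbit segments, comes from \cite{Bo}.

\begin{lemma}\label{slow}
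Let $U$ be a unitary automorphism of a Hermitian bundle $F\to\TT^d$ of complex rank $m\ge1$, covering the shift. Suppose that $\widetilde F$ is real. Then there are continuous fields of conjugations $\kappa$ on $F$ for which
$\sup_\theta\|U(\theta)\kappa(\theta)U(\theta)^{-1}-\kappa(\theta+\alpha)\|$
is arbitrarily small.
\end{lemma}

\begin{proof}
By approximation we may assume that $F$ and $U$ are smooth, and that $\widetilde F$ carries a smooth field of conjugations $\kappa_0$. The \emph{track} of a field $\kappa$ at $y\in\TT^{d+1}$ is the path
\[
\gamma_y(t):=\Phi^{-t}\kappa(y+t\beta)\Phi^{t}
\]
in the manifold of conjugations of the fibre $\widetilde F_y$. It suffices to find a continuous field whose tracks have arbitrarily small Lipschitz constant. Below, $\eta>0$ is small, and $C_1,C_2$ depend only on $m$.

\emph{Removing the winding.} The manifold of conjugations is the Lagrangian Grassmannian $U(m)/O(m)$. The map $\kappa\mapsto\det b$ induces an isomorphism of its fundamental group onto $\ZZ$ \cite{Ar}. Hence a smooth path along which $\arg\det b$ changes by $\varphi$ is smoothly homotopic, with fixed ends, to a path of length at most $C_1(1+|\varphi|)$.

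Let $\rho(y)$ be the derivative of $\arg\det b$ along the track of $\kappa_0$ at $y$, taken at $t=0$. Multiplying $\kappa_0$ by $e^{2\pi\iu\la n,y\ra}$ adds $2\pi m\la n,\beta\ra$ to $\rho$. We may therefore assume that $|\int\rho|<\eta$. By unique ergodicity, for all large $T$,
\[
\Big|\int_0^T\rho(y+t\beta)\,dt\Big|\le\eta T\qquad\text{for all }y .
\]
By \eqref{small} we can take $T\ge1/\eta$ with $1/T=\la n,\beta\ra$ for a primitive $n\in\ZZ^{d+1}$. Let $X$ be the subtorus $\{y:\la n,y\ra\in\ZZ\}$, with normalized Haar measure $dx$. The map $(x,t)\mapsto x+t\beta$ is a bijection of $X\times[0,T)$ onto $\TT^{d+1}$, and it carries $dx\,dt/T$ to the Haar measure.

\emph{Shortening the tracks on average.} Consider the tracks $\gamma_x$ of $\kappa_0$ for $x\in X$ and $t\in[0,T]$. For each $x_0$ choose a smooth homotopy $\gamma_{x_0,s}$, $0\le s\le1$, with fixed ends, from $\gamma_{x_0}$ to a path of length at most $C_1(1+\eta T)$. In a unitary trivialization near $x_0$ put
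\[
R_x(t):=\big(\gamma_x(t)\gamma_{x_0}(t)\big)^{1/2},\qquad \gamma_{x,s}(t):=R_x(t)\gamma_{x_0,s}(t)R_x(t)^{-1}.
\]
By \eqref{root} this is a homotopy with fixed ends starting at $\gamma_x$. For $x$ in a small compact neighbourhood of $x_0$, the length of $\gamma_{x,1}$ is at most $C_1(1+\eta T)+1$.

Cover $X$ by the interiors of finitely many such neighbourhoods. Let $\ell$ bound the lengths of all the paths $\gamma_x$ and $\gamma_{x,s}$ involved. Choose disjoint open sets $O_i$, one inside each neighbourhood, whose union has full measure. Choose $\chi_i\in C_0^\infty(O_i,[0,1])$ with $\sum\chi_i=1$ outside a set of measure less than $1/\ell$. Replace $\gamma_x$ by $\gamma_{x,\chi_i(x)}$ for $x\in O_i$.

The ends of the paths are unchanged, so the new paths are the tracks of a continuous field $\kappa_1$. The speed $\delta(y)$ of these tracks is a piecewise continuous function on $\TT^{d+1}$, and
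\[
\int\delta\le\frac{C_1(1+\eta T)+2}{T}\le C_2\eta .
\]

\emph{Equalizing the speed.} Take a trigonometric polynomial $f>\delta$ with mean $\bar f\le(C_2+1)\eta$. Write $f=\bar f+\la\beta,\nabla q\ra$ with a trigonometric polynomial $q$. The function $\tau\mapsto\bar f\tau+q(y+\tau\beta)$ has derivative $f(y+\tau\beta)>0$. So it has a unique zero $\tau(y)$, which is continuous in $y$. Put
\[
\kappa(y):=\Phi^{-\tau(y)}\kappa_1\big(y+\tau(y)\beta\big)\Phi^{\tau(y)} .
\]
The track of $\kappa$ at $y$ is the track of $\kappa_1$ reparametrized by $\sigma(t):=t+\tau(y+t\beta)$. By the definition of $\tau$ we have $\bar f\sigma(t)+q(y+\sigma(t)\beta)=\bar ft$. Hence $\sigma$ is increasing, and the length of the track between $t_1<t_2$ is at most
\[
\int_{\sigma(t_1)}^{\sigma(t_2)}f(y+s\beta)\,ds=\bar f\,(t_2-t_1).\qedhere
\]
\end{proof}

We now finish the proof of (\ref{A1}). By Step 3 we may assume that $U:=B|_{F^c}$ is unitary, and we keep the metric fixed from now on. By Lemma~\ref{slow} and \eqref{root}, there are a field $\kappa$ and a unitary automorphism $U'$, arbitrarily close to $U$, with $U'(\theta)\kappa(\theta)=\kappa(\theta+\alpha)U'(\theta)$.

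Here we apply the splitting of \cite{BP}, with $\kappa$ as the coupling. The map $e^{\e\kappa}$ is symplectic. The automorphism $U'e^{\e\kappa}$ preserves the two eigenbundles of $\kappa$ and multiplies lengths in them by $e^{\e}$ and $e^{-\e}$. Together with $B|_{F^u\oplus F^s}$, it defines a hyperbolic cocycle close to $B$ for small $\e>0$.

\subsection*{Step 5: Few frequencies or few channels}
We shall use that $H^*(\TT^D;\ZZ)$ has no torsion, and that all squares of positive degree vanish in $H^*(\TT^D;\ZZ_2)$. For characteristic classes we refer to \cite{MS}.

\begin{lemma}\label{real}
Let $d\le3$ or $W\le2$. If $B$ is homotopic to a constant and has a trichotomy, then $\widetilde F^c$ is real.
\end{lemma}

\begin{proof}
The suspension of the whole bundle is trivial, and $\widetilde F^u$ is Lagrangian in $\widetilde F^u\oplus\widetilde F^s$. So, as complex bundles,
\[
\widetilde F^c\oplus(\widetilde F^u\otimes\CC)\cong\TT^{d+1}\times\CC^W .
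\]
The first Chern class of a complexification is $2$-torsion, so $c_1(\widetilde F^c)=0$. Hence $\widetilde F^c$ is trivial if $m\le1$. It is also trivial if $m=W$. This settles the case $W\le2$.

Let $m\ge2$ and $d+1\le4$. Over a complex of dimension at most four, $SU(m)$-bundles are classified by $c_2$. For $d\le2$ the bundle is therefore trivial. For $d=3$ the class $c_2(\widetilde F^c)=-c_2(\widetilde F^u\otimes\CC)$ reduces modulo $2$ to $w_2(\widetilde F^u)^2=0$. Thus $c_2(\widetilde F^c)=-2k\,e_1e_2e_3e_4$, where $k\in\ZZ$ and the $e_j$ form a basis of $H^1(\TT^4;\ZZ)$. Let $\mathcal L$ be the line bundle with $c_1(\mathcal L)=k\,e_1e_2+e_3e_4$. Comparing Chern classes, we get $\widetilde F^c\cong\mathcal L\oplus\overline{\mathcal L}\oplus\CC^{m-2}$. This is the complexification of $\mathcal L_\RR\oplus\RR^{m-2}$.
\end{proof}

We need the following consequence of \cite[Theorem 5]{BV}: for a residual set of cocycles $B\in C(\TT^d,\Sp(2W,\RR))$, the Oseledets splitting is trivial or dominated along almost every orbit. Since all orbits are dense, such a splitting extends to a continuous invariant splitting over $\TT^d$. Group its summands according to the sign of the Lyapunov exponent. The shift is uniquely ergodic, so the growth of $B^{n}$ and $B^{-n}$ on each continuous invariant subbundle is bounded uniformly by the extreme exponents \cite{Fu}. Thus the cocycles having a trichotomy with neutral centre are dense.

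Let now $d\le3$ or $W\le2$, and let $v$ and $E$ be given. Replacing $v$ by $v-E$, we may take $E=0$. By Lemma~\ref{control}, after an arbitrarily small change near $K$ points of one orbit, $v$ satisfies the hypothesis of Lemma~\ref{project}. The cocycle $S_v$ is homotopic to $S(0)$, and so are all nearby cocycles. By the preceding paragraph, Lemma~\ref{real} and (\ref{A1}), $S_v$ is a limit of hyperbolic cocycles. By Lemma~\ref{project} and (F1), there are $v'$ arbitrarily close to $v$ with $0\notin\Sigma_{v'}$.

So the set $\{v:E\notin\Sigma_v\}$ is dense. It is open because resolvent sets are stable under small bounded perturbations. Intersecting over rational $E$, we obtain a dense $G_\delta$ set of potentials with nowhere dense spectrum. An isolated point of $\Sigma_v$ would be an eigenvalue of every $H_{v,\theta}$, of multiplicity at most $2W$. This is impossible, since a spectral projection of an ergodic operator almost surely has rank zero or infinity \cite{PF}. Assertion (\ref{A2}) is proved.

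\subsection*{Step 6: A coupling of rank one}
Fix a smooth map $z_0:\TT^5\to S^5\subset\CC^3$ of degree one. Let $z_0^\perp$ be the complex rank two bundle of Hermitian orthogonal complements.

\begin{lemma}\label{notreal}
The bundle $z_0^\perp$ is not real.
\end{lemma}

\begin{proof}
We first show that it is not trivial. A unit section $w$ would give a lift of $z_0$ to $SU(3)$, namely the matrix with columns $z_0$, $w$ and $\overline{z_0\times w}$. The projection $SU(3)\to S^5$ pulls the generator of $H^5(S^5;\ZZ_2)$ back to $\mathrm{Sq}^2x_3$, where $x_3$ generates $H^3(SU(3);\ZZ_2)$, see \cite{BS}. By the Cartan formula, all Steenrod squares of positive degree vanish on a torus. So $z_0$ would have even degree, which is false.

Suppose now that $z_0^\perp\cong P\otimes\CC$ for a real plane bundle $P$. We claim that $P$ is pulled back from $\TT^2$.

If $P$ is orientable, it is a complex line bundle $\mathcal L$, and $c_1(\mathcal L)^2=-c_2(z_0^\perp)=0$, because $z_0^\perp$ is stably trivial. By the normal form of integral alternating forms, $c_1(\mathcal L)=k\,e_1e_2$ in a suitable basis of $H^1(\TT^5;\ZZ)$. This proves the claim in the orientable case.

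If $P$ is not orientable, write $\TT^5=\TT^1\times\TT^4$ so that $w_1(P)$ comes from the first factor. Then $P$ is glued from an oriented bundle over $\TT^4$ by an isometry reversing the orientation. The Euler class of that bundle equals its own negative, so the bundle is trivial. The gluing map takes $\TT^4$ to the circle $O(2)\setminus SO(2)$. Up to homotopy it factors through a homomorphism $\TT^4\to\TT^1$, and the claim follows again.

Over $\TT^2$ a complexification has $c_1=0$ and is therefore trivial. Hence $z_0^\perp$ is trivial, a contradiction.
\end{proof}

Let $D:=d+1\ge5$, $W\ge3$ and $0<\e<1$. Put $z(y):=z_0(M'y)$ for $y\in\TT^D$, where $M'$ consists of five rows of a matrix in $GL(D,\ZZ)$. By \eqref{small} we can arrange that $|\dot z|\le\e^2$, the dot denoting the derivative along $\beta$. The bundle $z^\perp$ is not real, since its restriction to a suitable subtorus is $z_0^\perp$. The matrix
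\[
Q:=\dot zz^*-z\dot z^*-(z^*\dot z)zz^*
\]
is skew-Hermitian, has norm $O(\e^2)$, and satisfies $Qz=\dot z$. On $\CC^3\oplus\CC^{W-3}=\RR^{2W}$ consider the linear Hamiltonian system
\begin{equation}\label{model}
\dot w=Qw+\e\,zz^T\bar w,\qquad \dot w'=\e\,\bar w',
\end{equation}
with coefficients evaluated at $y+t\beta$. If $w=cz+f$ with $f\perp z$, the first equation becomes $\dot c=\e\bar c$, $\dot f=Qf$. Thus \eqref{model} has a trichotomy with $C=1$, $\lambda=\e$, $\mu=0$ and the mutually orthogonal bundles
\[
F^u=\RR z\oplus\RR^{W-3},\qquad F^s=\iu F^u,\qquad F^c=z^\perp .
\]
Let $B_\e(\theta)$ be the time-one map of \eqref{model} starting at $y=(\theta,0)$. It is a cocycle with $B_\e=I+O(\e)$. The flow of \eqref{model} identifies its suspended centre with $z^\perp$.

Take a small vector $a$ from Lemma~\ref{control}, so that $S(a)=G\diag(e^{\iu\vartheta_j})G^{-1}$. Choose $n_j\in\ZZ^d$ with $|e^{2\pi\iu\la n_j,\alpha\ra}-e^{\iu\vartheta_j}|<\e$, and put $Y(\theta):=G\diag(e^{2\pi\iu\la n_j,\theta\ra})$. Then
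\[
Y(\theta+\alpha)B_\e(\theta)Y(\theta)^{-1}=S(a)+O(\e).
\]
For small $\e$, Lemma~\ref{project} shows that $B_\e$ is conjugate to $S_{v'}$, with $v'$ as close to the constant $a$ as we wish. Conjugate cocycles have isomorphic suspended centres. By (\ref{A1}) and (F1), $0\in\Sigma_v$ for all $v$ in a neighbourhood of $v'$.

This neighbourhood contains a ball of some radius $2r$ centred at a trigonometric polynomial $v_*$ close to $v'$. If $\|v-v_*\|<r$ and $|E|\le r$, then $0\in\Sigma_{v-E}$, that is, $E\in\Sigma_v$. This proves (\ref{A3}) and completes the proof of Theorem~\ref{main}.

\section{Examples}

We apply the same arguments to three other models. In the last two, $\beta\in\RR^D$ is any vector with rationally independent components.

\subsection{Matrix-valued potentials}
Let $\Sym_W$ be the space of real symmetric $W\times W$ matrices. Replace $\Delta+\diag v$ in \eqref{H} by an arbitrary $V\in C(\TT^d,\Sym_W)$, as in \cite{KS}. The extension of $\Pi$ to $(\Sym_W)^K$ is polynomial and is a submersion at the point found in Lemma~\ref{control}. So Lemma~\ref{project} and Step 5 are unchanged. The obstruction of Step 6 is stable among all cocycles. Hence Cantor spectrum is generic in $C(\TT^d,\Sym_W)$ if and only if $d\le3$ or $W\le2$.

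\subsection{Coupled quantum wires}
Consider $-d^2/dt^2+V(y+t\beta)$ in $L_2(\RR,\CC^W)$, with $V\in C(\TT^D,\Sym_W)$ and $D\ge2$. We claim that the spectrum is nowhere dense for generic $V$ if and only if $D\le4$ or $W\le2$.

The return map to the section $\{y_D=0\}$ is a minimal shift of $\TT^{D-1}$. The monodromy between consecutive returns is a cocycle homotopic to a constant, and (F1) holds for it. It remains to replace Lemma~\ref{control}.

Suppose that $V$ has simple eigenvalues at an interior time $t_0$ of one return segment; this is a dense condition. Let $U(t)$ be the $W\times2W$ fundamental matrix, so that $\ddot U=(V-E)U$. Suppose the derivative of the monodromy with respect to perturbations supported inside the segment is not onto. Then there is a symmetric $A\ne0$ with $UAU^T\equiv0$ on the segment. Put $R:=\dot UAU^T$ and $N:=\dot UA\dot U^T$. Differentiating, we get $R+R^T=0$ and $\dot R=N$. As $N$ is symmetric, $N=0$, and then $0=\dot N=RV-VR$. An antisymmetric matrix commuting with $V(t_0)$ is zero. So $UAU^T$, $R$ and $N$ all vanish at $t_0$, which forces $A=0$.

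Thus finitely many perturbations supported inside the segment make the monodromy a submersion. The proof of Lemma~\ref{project} then applies with $K=1$. Steps 5 and 6 give the claim with $d=D-1$. In Step 6 one starts from a constant $V$ with distinct eigenvalues below $E$.

\subsection{A planar Dirichlet waveguide}
Finally, we return to the setting of \cite{BP}. On the strip $(0,\pi)\times\RR\ni(x,t)$ consider the Dirichlet operator
\[
-\partial_x^2-\partial_t^2+V(x,y+t\beta),\qquad V\in C([0,\pi]\times\TT^D,\RR).
\]
Its spectrum does not depend on $y$. Put $\psi_j(x):=\sqrt{2/\pi}\sin jx$. Fix $E\in(9,16)$ such that the numbers $k_j:=\sqrt{E-j^2}$, $j=1,2,3$, are rationally independent. This excludes only countably many values of $E$.

\begin{proposition}
Let $D\ge5$. For every small $\e>0$ there is a smooth $V_\e$ with $\|V_\e\|=O(\e)$ such that the spectrum contains $[E-\e^2,E+\e^2]$ whenever $\|V-V_\e\|\le\e^2$.
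\end{proposition}

\begin{proof}
Take $z$ as in Step 6. Take $\varphi_j(y):=2\pi\la n_j,y\ra$ with $n_j\in\ZZ^D$ and $|\dot\varphi_j-k_j|\le\e^2$, and put
\[
V_\e:=4\e\sum_{1\le j\le l\le3}\frac{\sqrt{k_jk_l}}{\|\psi_j\psi_l\|^2_{L_2}}\,
\operatorname{Im}\big(z_jz_le^{-\iu(\varphi_j+\varphi_l)}\big)\,\psi_j(x)\psi_l(x).
\]
It suffices to show that $E$ belongs to the spectrum when $\|V-V_\e\|\le2\e^2$.

\emph{Reduction to the open channels.} Write a real solution at energy $E$ as $u=\sum_{j\le3}u_j(t)\psi_j+u_\perp$. On the span of the $\psi_j$ with $j\ge4$ put $\Lambda:=(-\partial_x^2-E)^{1/2}$, so that $\Lambda\ge2\nu:=\sqrt{16-E}$. The solutions with finite norm $\sup_te^{-\nu|t|}\|u(t)\|_{L_2(0,\pi)}$ are exactly those of
\begin{align*}
u_j(t)&=u_j(0)\cos k_jt+\dot u_j(0)\frac{\sin k_jt}{k_j}+\int_0^t\frac{\sin k_j(t-s)}{k_j}\la Vu(s),\psi_j\ra\,ds,\\
u_\perp(t)&=-\int_\RR\frac{e^{-\Lambda|t-s|}}{2\Lambda}\,(Vu)_\perp(s)\,ds .
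\end{align*}
The integral terms have norm $O(\e)$. So these solutions form a six-dimensional space, parametrized at any one time by the amplitudes
\[
w_j:=e^{\iu\varphi_j}\big(k_j^{1/2}u_j+\iu k_j^{-1/2}\dot u_j\big).
\]
Moreover, $u_\perp(t)$ and $\dot u_\perp(t)$ are linear functions of $w(t)$, of norm $O(\e)$ and continuous in $y+t\beta$. With $V_{jl}:=\la V_\e\psi_j,\psi_l\ra$ we obtain
\begin{equation}\label{reduced}
\dot w_j=\frac\iu2\sum_{l\le3}\frac{V_{jl}}{\sqrt{k_jk_l}}
\Big(e^{\iu(\varphi_j-\varphi_l)}w_l+e^{\iu(\varphi_j+\varphi_l)}\bar w_l\Big)+O(\e^2)w .
\end{equation}
Here and below the remainders are continuous real-linear maps depending on $y+t\beta$. The system preserves the Wronskian of two solutions, a symplectic form that is $O(\e^2)$-close to the standard one.

\emph{The first-order coupling.} The non-oscillating part of \eqref{reduced} is $\e zz^T\bar w$. Every other coefficient has the form $\e ge^{\iu\varphi}$, where $g=O(1)$, $\dot g=O(\e^2)$, and $\varphi$ is a non-trivial integer combination of the $\varphi_j$ with bounded coefficients. So $|\dot\varphi|$ is bounded below. Hence these terms equal $\dot Y+O(\e^3)$ for a matrix function $Y=O(\e)$ on $\TT^D$. After the substitution $w\mapsto(I+Y)w$, the system \eqref{reduced} differs by $O(\e^2)$ from the first equation of \eqref{model}.

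Apply (F2) in the time variable $\e t$, in which the constants for \eqref{model} do not depend on $\e$. We obtain a trichotomy whose centre is $O(\e)$-close to $z^\perp$. Equipped with the Wronskian, this centre is isomorphic to $z^\perp$ as a symplectic bundle, so it is not real. By the argument of Step 2, the system \eqref{reduced} is not hyperbolic.

By the theorem of Sacker and Sell \cite{SS1}, a linear system over a minimal flow that is not hyperbolic has a non-zero bounded solution for some $y$. For the corresponding $u$, the norms $\|u(t)\|$ and $\|\dot u(t)\|$ are bounded. Cutting $u$ off smoothly on long intervals gives a Weyl sequence at the energy $E$.
\end{proof}

\end{document}
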